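\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\EE}{{\cal E}}
\newcommand{\x}{{\bf x}}
\newcommand{\one}{{\bf 1}}
\newcommand{\Proof}{\noindent{\it Proof}. }
\newcommand{\qed}{\quad$\blacksquare$\vspace{2mm}}

\begin{document}

\begin{center}{\Large\bf Brownian particles with Coulomb repulsion:\\
Positivity of the self-diffusion matrix}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent The Coulomb gas in $\R^d$, $d\ge2$, is the equilibrium state of Brownian particles which repel each other through the Newtonian potential in a neutralizing background. We prove that a tagged particle of this system is diffusive at every temperature. Its mean square displacement is of order $t$, uniformly in the number $N$ of particles, up to times of order $N^{2/d}$. Almost every ergodic component of any stationary thermodynamic limit has a positive definite self-diffusion matrix. We also prove an invariance principle. The results include the Ginibre ensemble, for which sub-diffusivity has been asserted in the literature. The proof rests on an idea of Kondratiev, Lytvynov, and R\"ockner: weighting particles by the inverse Papangelou intensity makes their distribution flat. We use it to bound the cost of exchanging two particles.
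\end{abstract}

\noindent{\it Mathematics Subject Classification}. Primary: 60K35, 60J60. Secondary: 60F17, 82C22.

\section{Introduction}

A system of interacting Brownian particles is a diffusion in which every particle is driven by the force of the others and by its own white noise. Its equilibrium states are Gibbs measures. A basic question is whether a single, tagged, particle spreads diffusively or is held in a cage by its neighbours.

We study this question for the Coulomb interaction. Let $d\ge2$, let $\beta>0$, and let $g$ be the fundamental solution of $-\Delta$, so that $g(x)=-\frac1{2\pi}\log|x|$ if $d=2$ and $g(x)$ is a positive multiple of $|x|^{2-d}$ if $d\ge3$. Put
\[
H(\x)=\sum_{i<j}g(x_i-x_j)+\sum_i\frac{|x_i|^2}{2d},\qquad \x=(x_1,\dots,x_N)\in(\R^d)^N,
\]
and consider the stationary solution of
\begin{equation}\label{sde}
dX_i(t)=-\beta\nabla_iH({\bf X}(t))\,dt+\sqrt2\,d\omega_i(t),\qquad i=1,\dots,N,
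\end{equation}
where the $\omega_i$ are independent Brownian motions. The particles fill, with density one, the centered ball of volume $N$. We denote its radius by $L$. The case $d=2$, $\beta=4\pi$ is the Ginibre ensemble.

For short-range potentials, invariance principles for a tagged particle were obtained in \cite{GuP,DFGW,O98a}, along the lines of Kipnis and Varadhan \cite{KV}. The limiting covariance is given by a variational formula, and whether it vanishes is a separate problem. In dimension $d\ge2$, its positivity was proved in \cite{KV,Sp} for lattice gases, and by H.~Osada \cite{O98b} for Brownian particles with a hard core and a short-range potential.

The Coulomb potential is not integrable, and these results do not apply to it. The infinite dynamics was constructed in \cite{O12} for the Ginibre ensemble and in \cite{OO} for general $d$ and $\beta$. As for the tagged particle, the only work we know is \cite{O21}. It asserts that the self-diffusion matrix of the Ginibre dynamics is zero, and attributes this to the rigidity of the Ginibre point process (cf.\ \cite{GP}). For other temperatures, and for $d\ge3$, we know of no result in either direction.

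In this paper, we show that the tagged particle is diffusive in all these cases. For every $d\ge2$ and $\beta>0$ there is $c>0$ such that, for all large $N$,
\begin{equation}\label{msd}
c\,t\le{\bf E}|X_1(t)-X_1(0)|^2\le2d\,t,\qquad 0\le t\le L^2/4.
\end{equation}
A local version holds for the particles which start in any large ball in the bulk (Theorem~\ref{main}). In infinite volume, the self-diffusion matrix is positive definite (Theorem~\ref{selfdiff}). For the Ginibre ensemble these results contradict the assertion of \cite{O21}, see Remark~\ref{gin}. We have not located the step of \cite{O21} which fails, and nothing below depends on that paper.

Our starting point is the paper of Kondratiev, Lytvynov, and R\"ockner \cite{KLR}. For a Gibbs measure $\mu$ with short-range potential $\phi$ and activity $z$, they use the Georgii--Nguyen--Zessin identity \cite{NZ} in the form
\[
\int\mu(d\gamma)\sum_{x\in\gamma}e^{\sum_{y\in\gamma\setminus\{x\}}\phi(x-y)}|\nabla_xF(\gamma)|^2
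=z\int\mu(d\gamma)\int|\nabla_xF(\gamma\cup\{x\})|^2\,dx .
\]
The inverse Papangelou intensity on the left removes the interaction from the variable which is differentiated. In \cite{KLR}, this leads to a new dynamics without drift. We use it as a tool for \eqref{sde}, in two ways.

Applied to two particles, it yields a flat form, which satisfies the Euclidean Poincar\'e inequality. So the Dirichlet form of \eqref{sde} controls the exchange of two labels, at a price given by the variation of the Papangelou intensity along a path. Applied to $k$ particles, it shows that among any $k$ neighbours there is one for which this price has high moments. The label can then travel from one such particle to the next. Exchanges leave the unlabeled configuration unchanged, so rigidity is no obstacle.

Lower bounds by exchanges go back to \cite{KV,Sp,O98b}. Our $k$-particle estimate is a variant of the isotropic averaging of Lebl\'e \cite{Le} and Thoma \cite{T1,T2}, and a related resampling argument appears in \cite{CH}. The one result on Coulomb gases which our proofs quote is a local law of Armstrong and Serfaty \cite{AS}. We need it only to exclude large holes.

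The paper is organized as follows. Section~\ref{S2} contains preliminaries. In Section~\ref{S3}, we estimate the local energy of a particle, and in Section~\ref{S4}, we prove the exchange inequality. These are combined in Section~\ref{S5} into a lower bound for the Dirichlet form. Section~\ref{S6} contains the main theorems. The last of them is an invariance principle for the thermodynamic limit of the tagged path. The covariance in that theorem may be random, and we prove positivity only for its mean.

\section{The Coulomb gas and its dynamics}\label{S2}

We write $B(y,r)$ for the open ball with center $y$ and radius $r$, and $B(r):=B(0,r)$. Constants $c,C>0$ depend only on $d$ and $\beta$, constants $C_k$ also on $k$, and constants $C_d$ only on $d$. They may change from line to line.

Let $\mu_N(d\x):=Z_N^{-1}e^{-\beta H(\x)}d\x$, and let $\E$ be the expectation under $\mu_N$. We set $\gamma:=\sum_i\varepsilon_{x_i}$, where $\varepsilon_x$ is the Dirac mass at $x$. For a set $I$ of $k$ indices, let $U_I$ be the sum of those terms of $H$ which involve some $x_i$, $i\in I$. Up to a constant factor, $e^{-\beta U_I}$ is the $k$-point Papangelou intensity. By Fubini's theorem, for $G\ge0$,
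\begin{equation}\label{flat}
\E\big[e^{\beta U_I}G\big]=\frac{Z_{N-k}}{Z_N}\int\mu_{N-k}(d\x_{I^c})\int G(\x_I,\x_{I^c})\,d\x_I .
\end{equation}
This is the canonical, $k$-particle form of the identity used in \cite{KLR}. The inner integral is invariant under shifts. Hence, if ${\bf v}\in(\R^d)^N$ vanishes outside $I$,
\begin{equation}\label{shift}
\E\big[e^{-\beta(H(\x+{\bf v})-H(\x))}G(\x)\big]=\E\,G(\x-{\bf v}).
\end{equation}

We need the following special case of \cite[Theorem~1]{AS}. The measure $m_N$ in it is the thermal equilibrium measure, see also \cite{AS2}.

\begin{prop}\label{as}
There is $C$ such that, for $N\ge C$, there is a measure $m_N$ with density between $1/C$ and $C$ on $B(L/2)$ which has the following property. For each cube $Q\subset B(L/2)$ of side $s\ge C$, the discrepancy $\delta:=\gamma(Q)-m_N(Q)$ satisfies
\[
\log\E\exp\big(C^{-1}s^{2-d}\delta^2\min(1,|\delta|s^{-d})\big)\le Cs^d .
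\]
\end{prop}

If $\gamma(Q)<k$ and $s$ is large, then $|\delta|\ge cs^d$. So Markov's inequality gives, for each $k$,
\begin{equation}\label{hole}
\mu_N\big(\gamma(B(y,r))<k\big)\le C_k\,e^{-cr^{d+2}}\qquad\text{whenever }B(y,r)\subset B(L/2).
\end{equation}

The form $\EE(F):=\E|\nabla F|^2$, $F\in C_0^\infty((\R^d)^N)$, is closable on $L^2(\mu_N)$, and $\nabla H\in L^2(\mu_N)$. By the standard theory \cite{FOT}, its closure $(\EE,D(\EE))$ is associated with a conservative, $\mu_N$-reversible diffusion ${\bf X}$ which solves \eqref{sde}. We denote by ${\cal L}$ its generator, by $P_t$ its semigroup, and by ${\bf E}$ the expectation for the stationary process.

An observable of the tagged particle is a function $F(\x)$ which is symmetric in $x_2,\dots,x_N$. Let $\cal C$ be the set of all such functions of class $C^1$. For $F\in\cal C$, let $F_i$ be obtained from $F$ by interchanging $x_1$ and $x_i$. Then interchanging $x_i$ and $x_j$ turns $F_i$ into $F_j$. For $\Lambda\subset\R^d$, we put
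\[
|\nabla^\Lambda F|^2:=\sum_{j:\,x_j\in\Lambda}|\nabla_jF|^2 .
\]

\section{The local energy of a particle}\label{S3}

Let $\chi_r$ be the uniform probability density on $B(r)$. Let $g_r$ be $g$ minus its value on $\partial B(r)$, and let $\kappa_r:=g-g*\chi_r$. By Newton's theorem, $\kappa_r=0$ outside $B(r)$, and
\begin{equation}\label{kappa}
\kappa_r(z)=g_r(z)-\frac{r^2-|z|^2}{2d\,|B(r)|}>0,\qquad 0<|z|<r .
\end{equation}
For $0<|z|<r/2$ and $|z'|\le2r$, we have
\begin{gather}
r^{2-d}+\int_{B(r)}|\nabla g(v-z)|\,|v|^{1-d}\,dv\le C_d\,\kappa_r(z),\label{k1}\\
\int|g_r(v-z')|\,\chi_r(v)\,dv\le C_d\,r^{2-d}.\label{k2}
\end{gather}
Indeed, by scaling we may take $r=1$. Then \eqref{k2} is the local integrability of $g$. The integral in \eqref{k1} is $O(|z|^{2-d})$ for $d\ge3$ and $O(\log(1/|z|))$ for $d=2$, which is the order of $\kappa_1(z)$.

Let $\x$ consist of distinct points. The potential felt by the $i$-th particle is
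\[
W_i(y):=\sum_{j\ne i}g(y-x_j)+\frac{|y|^2}{2d},
\]
and we put $W_{ij}:=W_i-g(\cdot-x_j)$ and $u_i(v):=W_i(x_i+v)-W_i(x_i)$. With $u_i^-$ the negative part of $u_i$, define
\[
K_i(r):=\sum_{j\ne i}\kappa_r(x_j-x_i),\qquad D_i(r):=r^2+\int u_i^-\chi_r\,dv .
\]
Thus $D_i(r)$ measures how much energy the particle can release by moving within distance $r$. We have
\begin{equation}\label{mean}
\int u_i\,\chi_r\,dv=\frac{r^2}{2(d+2)}-K_i(r),
\end{equation}
and consequently
\begin{equation}\label{KD}
K_i(r)\le D_i(r),\qquad\int|u_i|\,\chi_r\,dv\le2D_i(r).
\end{equation}

\begin{lem}\label{force}
If $j\ne i$ and $|x_j-x_i|<r/2$, then
\[
\int_{B(r/4)}\frac{|\nabla W_{ij}(x_i+v)|}{|v|^{d-1}}\,dv+\int_{B(r)}\frac{|\nabla g(x_i-x_j+v)|}{|v|^{d-1}}\,dv\le C_d\,D_i(r).
\]
\end{lem}

\Proof Let $z_l:=x_l-x_i$ and $J:=\{l\ne i:|z_l|<r/2\}$. On $B(r/2)$,
\[
u_i(v)=h(v)+\frac{|v|^2}{2d}+\sum_{l\in J}g_r(v-z_l),
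\]
where $h$ is harmonic. By \eqref{k1} and \eqref{KD}, $|J|\,r^{2-d}\le C_dD_i(r)$. So, by \eqref{k2} and \eqref{KD}, the mean of $|h|$ over $B(r/2)$ is at most $C_dD_i(r)$. The interior estimate for harmonic functions gives $|\nabla h|\le C_dD_i(r)/r$ on $B(r/4)$. Since $r\le D_i(r)/r$, we get
\[
|\nabla W_{ij}(x_i+v)|\le C_d\,\frac{D_i(r)}r+\sum_{l\in J\setminus\{j\}}|\nabla g(v-z_l)|,\qquad v\in B(r/4).
\]
Integrate against $|v|^{1-d}$, apply \eqref{k1} to each $z_l$, $l\in J$, and use $K_i(r)\le D_i(r)$.\qed

\begin{prop}\label{mom}
For all $k\ge1$, $r\ge1$, $y\in\R^d$, and all $N$,
\begin{gather}
\E\,\gamma(B(y,r))^k\le C_k\,r^{dk},\label{num}\\
\E\sum_{|I|=k}\ \prod_{i\in I}\one_{B(y,r/4)}(x_i)\,e^{\beta D_i(r)/2}\le e^{C_kr^2}.\label{expo}
\end{gather}
\end{prop}

\Proof Fix $I$ with $|I|=k$, and suppose that $x_i\in B(y,r/4)$ for $i\in I$. For ${\bf v}$ vanishing outside $I$, put $\Theta({\bf v}):=H(\x+{\bf v})-H(\x)$. Then
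\begin{multline*}
\Theta({\bf v})=\sum_{i\in I}u_i(v_i)+\sum_{\{i,j\}\subset I}\big[g_r(x_i+v_i-x_j-v_j)\\
-g_r(x_i+v_i-x_j)-g_r(x_i-x_j-v_j)+g_r(x_i-x_j)\big].
\end{multline*}
Let the $v_i$ be independent, with densities
\[
\psi_i:=\frac{1+\one_{\{u_i<0\}}}{1+q_i}\,\chi_r\le2\chi_r,\qquad q_i:=\int_{\{u_i<0\}}\chi_r\,dv\in[0,1].
\]
By \eqref{mean},
\[
\int u_i\psi_i\,dv=\frac1{1+q_i}\Big(\frac{r^2}{2(d+2)}-K_i(r)-\int u_i^-\chi_r\,dv\Big)\le2r^2-\frac{K_i(r)+D_i(r)}2 .
\]
By \eqref{k2}, the first three terms in the square bracket have means bounded by $C_d$. By \eqref{kappa}, the fourth terms add up to at most $\frac12\sum_{i\in I}K_i(r)+C_dk^2$. The terms with $K_i(r)$ cancel, so the mean of $\Theta$ is at most $C_kr^2-\frac12\sum_{i\in I}D_i(r)$. By Jensen's inequality and $\psi_i\le2\chi_r$,
\[
\prod_{i\in I}e^{\beta D_i(r)/2}\le e^{C_kr^2}\int e^{-\beta\Theta({\bf v})}\prod_{i\in I}\chi_r(v_i)\,dv_i .
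\]
The measure on the right no longer depends on $\x$. Multiply by $\prod_{i\in I}\one_{B(y,r/4)}(x_i)$, take expectations using \eqref{shift}, and sum over $I$. This gives
\begin{equation}\label{star}
\E\sum_{|I|=k}\ \prod_{i\in I}\one_{B(y,r/4)}(x_i)\,e^{\beta D_i(r)/2}\le e^{C_kr^2}\,\E\,\gamma(B(y,2r))^k .
\end{equation}

Let $M:=\sup_y\E\,\gamma(B(y,1))^k\le N^k$. Covering by unit balls and using Minkowski's inequality, we get $\E\,\gamma(B(y,r))^k\le C_kr^{dk}M$. Take $r=4$ in \eqref{star} and put $n:=\gamma(B(y,1))$. For $x_i\in B(y,1)$, \eqref{k1} and \eqref{KD} give $D_i(4)\ge c(n-1)$. Hence $\E[\binom nke^{c(n-1)}]\le C_kM$. Since $\binom nk\ge(n/k)^k$ for $n\ge k$, it follows that
\[
M\le n_0^k+C_k\,e^{-cn_0}M\qquad\text{for every }n_0\ge k.
\]
Choosing $n_0$ large, we get $M\le C_k$. This proves \eqref{num}, and \eqref{expo} follows from \eqref{star}.\qed

\section{Exchange of two particles}\label{S4}

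Denote by $\int_{[p,v]}$ the integral with respect to length over the segment from $p$ to $v$. In $\R^n$, polar coordinates centered at $p$ give, for $f\ge0$,
\begin{equation}\label{seg}
\int_{B(p,s)}dv\int_{[p,v]}f\le\frac{s^n}n\int_{B(p,s)}f(q)\,|q-p|^{1-n}\,dq .
\end{equation}

Let $B\subset\R^d$ be a ball of radius $\rho$. Fix $i\ne j$ and the positions of all other particles, and regard $U:=U_{\{i,j\}}$ as a function of the two remaining positions:
\[
U(z,z')=W_{ij}(z)+W_{ij}(z')+g(z-z').
\]
For $p,v\in B\times B$, let $V(p,v)\in[0,\infty]$ be the total variation of $U$ along $[p,v]$. If $x_i,x_j\in B$, we define
\[
T^B_{ij}:=\frac4{|B|^2}\int_{B\times B}V((x_i,x_j),v)\,dv .
\]

\begin{lem}\label{exch}
For $F\in\cal C$, put
\[
{\cal X}_B:=\sum_{i\ne j:\ x_i,x_j\in B}\frac{e^{-\beta T_{ij}^B}}{\gamma(B)}\,(F_i-F_j)^2 .
\]
Then
\[
\E\,{\cal X}_B\le C_d\,\rho^2\,\E\sum_{i:\,x_i\in B}|\nabla^BF_i|^2 .
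\]
\end{lem}

\Proof Fix $i\ne j$ and the other particles. Write $p=(x_i,x_j)$ and $p^*=(x_j,x_i)$, and let $G(p)$ and $T(p)$ stand for $F_i$ and $T_{ij}^B$. Then $G(p^*)=F_j$. Since $U$ is symmetric, $U(p^*)=U(p)$ and $T(p^*)=T(p)$.

By Markov's inequality, the set $S$ of those $v\in B\times B$ for which both $V(p,v)\le T(p)$ and $V(p^*,v)\le T(p)$ has measure at least $|B|^2/2$. For $v\in S$, the segments $[p,v]$ and $[p^*,v]$ lie in
\[
A_p:=\{q\in B\times B:U(q)\le U(p)+T(p)\}.
\]
Bound $|G(p)-G(p^*)|$ by the integral of $|\nabla G|$ over these two segments, average over $v\in S$, and apply \eqref{seg} in $\R^{2d}$ with $s=4\rho$. We obtain
\[
|G(p)-G(p^*)|\le C_d\int_{A_p}|\nabla G(q)|\,\Gamma(p,q)\,dq,\qquad
\Gamma(p,q):=|q-p|^{1-2d}+|q-p^*|^{1-2d}.
\]
The integral of $\Gamma$ over $B\times B$, in either variable, is at most $C_d\rho$. The Cauchy--Schwarz inequality and the definition of $A_p$ now give
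\[
e^{-\beta(U(p)+T(p))}|G(p)-G(p^*)|^2\le C_d\,\rho\int_{B\times B}|\nabla G(q)|^2e^{-\beta U(q)}\,\Gamma(p,q)\,dq .
\]
Integrate over $p\in B\times B$ with respect to Lebesgue measure. Then divide by $\gamma(B)$, which is constant as long as both particles stay in $B$, and integrate out the other particles against $\mu_{N-2}$. By \eqref{flat},
\begin{multline*}
\E\Big[\frac{\one_B(x_i)\one_B(x_j)}{\gamma(B)}\,e^{-\beta T^B_{ij}}(F_i-F_j)^2\Big]\\
\le C_d\,\rho^2\,\E\Big[\frac{\one_B(x_i)\one_B(x_j)}{\gamma(B)}\big(|\nabla_iF_i|^2+|\nabla_jF_i|^2\big)\Big].
\end{multline*}
Summation over $j\ne i$, and then over $i$, finishes the proof.\qed

\begin{lem}\label{barrier}
There is $C_*\ge1$, depending only on $d$, such that, whenever $x_i,x_j\in B$ and $r,r'\ge8\rho$,
\[
T_{ij}^B\le C_*\big(D_i(r)+D_j(r')\big).
\]
\end{lem}

\Proof Let $v=(z,z')$ be uniformly distributed on $B\times B$. Since $d\ge2$, the segment from $(x_i,x_j)$ to $v$ almost surely avoids the singularities of $U$, and then
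\[
V((x_i,x_j),v)\le\int_{[x_i,z]}|\nabla W_{ij}|+\int_{[x_j,z']}|\nabla W_{ij}|+\int_{[x_i-x_j,\,z-z']}|\nabla g| .
\]
The points $z$, $z'$, and $z-z'$ have densities bounded by $1/|B|$. They lie in $B(x_i,2\rho)$, $B(x_j,2\rho)$, and $B(x_i-x_j,4\rho)$, respectively. Apply \eqref{seg} in $\R^d$, and then Lemma~\ref{force}, to each of the three terms.\qed

\section{A lower bound for the Dirichlet form}\label{S5}

The next proposition says that an observable which is close to a linear function of the tagged position cannot have small energy.

\begin{prop}\label{coer}
There are $R_1$ and $C$ such that the following holds. Let $R\ge R_1$ and $\Lambda:=B(a,R)\subset B(L/2)$. Let $F\in\cal C$, and let $\xi:(\R^d)^N\to\R^d$ be bounded and measurable. Then
\[
\E|\xi|\le\frac CR\,\sup|\xi|+C\bigg(R^{-d}\,\E\sum_{i:\,x_i\in\Lambda}\Big(|\nabla^\Lambda F_i|^2+R^{-2}\,|F_i-\xi\cdot(x_i-a)|^2\Big)\bigg)^{1/2}.
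\]
\end{prop}

\Proof Fix an integer $k\ge8C_*$ depending only on $d$. For $R_1$ large, we have $N\ge k$ and $s:=R/5\ge4$. Define two measures on $\Lambda$ by
\[
m(A):=\E\sum_{i:\,x_i\in A}|\nabla^\Lambda F_i|^2,\qquad m'(A):=\E\sum_{i:\,x_i\in A}|F_i-\xi\cdot(x_i-a)|^2 .
\]

{\it Step 1. Choice of particles}. For $y\in\R^d$, let $\ell(y)$ be the least integer $\ell\ge1$ with $\gamma(B(y,\ell))\ge k$. Among the particles in $B(y,\ell(y))$, let $\iota(y)$ be the one for which $D_i(48\,\ell(y))$ is smallest, ties being broken by the index. Denote this smallest value by $D(y)$. On $\{\ell(y)=\ell\}$, the sum in \eqref{expo} with $r=48\ell$ contains a term which is at least $e^{k\beta D(y)/2}$. Since $k/2\ge4C_*$,
\begin{equation}\label{sel}
\E\big[\one_{\{\ell(y)=\ell\}}e^{4\beta C_*D(y)}\big]\le e^{C\ell^2},\qquad y\in\R^d,\ \ell\ge1 .
\end{equation}
By \eqref{hole},
\begin{equation}\label{ltail}
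\mu_N(\ell(y)=\ell)\le Ce^{-c\ell^{d+2}},\qquad y\in B(a,s+1),\ \ell\le s .
\end{equation}
Let $\Omega$ be the event that $\ell(y)\le s$ for all $y\in B(a,s+1)$. Cover $B(a,s+1)$ by at most $C_d$ balls of radius $s/4$ contained in $\Lambda$. If each of them contains $k$ particles, then $\Omega$ occurs. So \eqref{hole} gives $\mu_N(\Omega^c)\le C/R$.

{\it Step 2. Increments}. Put $\widetilde F(y):=F_{\iota(y)}$. Let $e$ be a coordinate vector, let $y\in B(a,s)$, and let $y':=y+e$. Note that $|\ell(y)-\ell(y')|\le1$.

On the event $\{\ell(y)=\ell\}$, $\ell\le s$, both chosen particles lie in $B:=B(y,3\ell)\subset\Lambda$. Moreover, $48\ell(y)$ and $48\ell(y')$ are both at least $24\ell$, that is, eight times the radius of $B$. Hence, by Lemma~\ref{barrier},
\[
|\widetilde F(y')-\widetilde F(y)|^2\le\gamma(B)\,e^{\beta C_*(D(y)+D(y'))}\,{\cal X}_B .
\]
(If $\iota(y)=\iota(y')$, the left-hand side is zero.) Apply H\"older's inequality with four equal exponents, and use \eqref{ltail}, \eqref{num}, and \eqref{sel} at $y$ and at $y'$:
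\[
\E\big[\one_{\{\ell(y)=\ell\}}\gamma(B)\,e^{\beta C_*(D(y)+D(y'))}\big]\le Ce^{C\ell^2-c\ell^{d+2}}\le Ce^{-2\ell}.
\]
The Cauchy--Schwarz inequality and Lemma~\ref{exch} now give
\[
\E\big[\one_\Omega|\widetilde F(y+e)-\widetilde F(y)|\big]\le C\sum_{\ell\le s}\ell\,e^{-\ell}\,m(B(y,3\ell))^{1/2}.
\]
By Fubini's theorem, $\int_{B(a,s)}m(B(y,3\ell))\,dy\le C\ell^dm(\Lambda)$. Therefore,
\begin{equation}\label{inc}
\E\Big[\one_\Omega\int_{B(a,s)}|\widetilde F(y+e)-\widetilde F(y)|\,dy\Big]\le Cs^{d/2}\,m(\Lambda)^{1/2}.
\end{equation}

{\it Step 3. Distance from the linear function}. Put $\zeta(y):=\widetilde F(y)-\xi\cdot(y-a)$. On $\{\ell(y)=\ell\}$,
\[
|\zeta(y)|\le\ell\sup|\xi|+\Big(\sum_{i:\,x_i\in B(y,\ell)}|F_i-\xi\cdot(x_i-a)|^2\Big)^{1/2}.
\]
Using \eqref{ltail} and arguing as in Step 2, we get
\begin{equation}\label{dist}
\E\Big[\one_\Omega\int_{B(a,s+1)}|\zeta(y)|\,dy\Big]\le Cs^d\sup|\xi|+Cs^{d/2}\,m'(\Lambda)^{1/2}.
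\end{equation}

{\it Step 4. Summation by parts}. Choose a smooth $\varphi$ supported in $B(a,s)$, with $0\le\varphi\le1$, $|\nabla\varphi|\le C/s$, and $\int\varphi\ge cs^d$. For every fixed $\x$,
\[
(\xi\cdot e)\int\varphi\,dy=\int\varphi(y)\big(\widetilde F(y+e)-\widetilde F(y)\big)\,dy-\int\big(\varphi(y-e)-\varphi(y)\big)\zeta(y)\,dy .
\]
Take absolute values, multiply by $\one_\Omega$, and use \eqref{inc} and \eqref{dist}:
\[
\E\big[\one_\Omega|\xi\cdot e|\big]\le Cs^{-1}\sup|\xi|+Cs^{-d/2}\big(m(\Lambda)^{1/2}+s^{-1}m'(\Lambda)^{1/2}\big).
\]
It remains to sum over the $d$ coordinate vectors and to recall that $\mu_N(\Omega^c)\le C/R$.\qed

\section{Diffusive behaviour of a tagged particle}\label{S6}

\subsection{Bounds on the displacement}

\begin{thm}\label{main}
Let $d\ge2$ and $\beta>0$. There are $c,C,R_0>0$, independent of $N$, with the following property. Let $R\ge R_0$, $B(a,R)\subset B(L/2)$, and $0<t\le R^2$. Put $J:=\{i:X_i(0)\in B(a,R)\}$ and $\Delta_i:=|X_i(t)-X_i(0)|$. Then
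\begin{gather}
cR^d\,t\le{\bf E}\sum_{i\in J}\Delta_i^2\le CR^d\,t,\label{m1}\\
{\bf E}\,\#\{i\in J:\Delta_i\ge c\sqrt t\,\}\ge cR^d.\label{m2}
\end{gather}
Moreover, \eqref{msd} holds whenever $L\ge2R_0$.
\end{thm}

\Proof Fix a unit vector $e$. Apply Proposition~\ref{coer} to $\Lambda=B(a,R/2)$ and $\xi=e$. For $R_0$ large, exchangeability gives
\begin{equation}\label{co}
N\Big(\EE(F)+R^{-2}\,\E\big[\one_\Lambda(x_1)\,|F-e\cdot(x_1-a)|^2\big]\Big)\ge cR^d,\qquad F\in{\cal C}.
\end{equation}
This extends to all $F\in D(\EE)$ which are symmetric in $x_2,\dots,x_N$, since one can symmetrize an approximating sequence from $C_0^\infty$.

Choose $f\in C_0^\infty(B(a,R))$ with $f(x)=e\cdot(x-a)$ on $\Lambda$ and $|\nabla f|\le C$. Regard $f$ as a function of $x_1$, and put $F:=P_tf$. For $\lambda\ge0$, both $(1-e^{-\lambda})^2$ and $\lambda e^{-2\lambda}$ are at most $1-e^{-\lambda}$. So, by the spectral theorem, both $\E(F-f)^2$ and $t\,\EE(F)$ are at most
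\[
\E\big[f\,(f-P_tf)\big]=\tfrac12\,{\bf E}|f(X_1(t))-f(X_1(0))|^2\le C\,{\bf E}\big[\one_{\{1\in J\}}\Delta_1^2\big].
\]
In the last step we used reversibility, and the fact that the difference vanishes unless $X_1(0)$ or $X_1(t)$ lies in $B(a,R)$. As $t\le R^2$, the lower bound in \eqref{m1} follows from \eqref{co}.

For the upper bound we use, as in \cite{KLR}, the Lyons--Zheng decomposition \cite{LZ}. The reversed process ${\bf X}(t-\cdot)$ solves \eqref{sde} with Brownian motions $\hat\omega_i$ which are independent of ${\bf X}(t)$. Subtracting the two equations gives
\begin{equation}\label{lz}
X_i(t)-X_i(0)=2^{-1/2}\big(\omega_i(t)-\hat\omega_i(t)\big).
\end{equation}
Put $b_i:=\sqrt2\,|\omega_i(t)|$ and $\hat b_i:=\sqrt2\,|\hat\omega_i(t)|$. Then $\Delta_i\le\max(b_i,\hat b_i)$, and hence
\[
\one_{\{i\in J\}}\Delta_i^p\le\one_{B(a,R)}(X_i(0))\,b_i^p+\one_{B(a,R+\hat b_i)}(X_i(t))\,\hat b_i^p .
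\]
By independence and \eqref{num},
\[
{\bf E}\sum_{i\in J}\Delta_i^p\le C\,{\bf E}\big[(R+b_1)^d\,b_1^p\big]\le CR^d\,t^{p/2},\qquad p=2,4.
\]
This proves \eqref{m1}. Next, for $\delta>0$, the Cauchy--Schwarz inequality gives
\[
cR^dt\le C\delta^2R^dt+\big(CR^dt^2\big)^{1/2}\big({\bf E}\,\#\{i\in J:\Delta_i\ge\delta\sqrt t\,\}\big)^{1/2}.
\]
Taking $\delta$ small, we get \eqref{m2}. Finally, \eqref{msd} follows from \eqref{m1} with $a=0$, $R=L/2$, and from \eqref{lz}.\qed

\subsection{The self-diffusion matrix in infinite volume}

Let $a_N$ be random points of $B(L/4)$, independent of $\x$. By \eqref{num}, the laws of $\sum_i\varepsilon_{x_i-a_N}$ are tight for the vague topology, and their limit points have all local moments finite. A translation invariant limit point will be called a {\it stationary Coulomb gas}. Such limits exist: take $a_N$ uniformly distributed. For $d=2$, $\beta=4\pi$, and $a_N=0$, the limit is the Ginibre point process.

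A cylinder function is a function $\Phi(\gamma)=h(\int\varphi_1\,d\gamma,\dots,\int\varphi_n\,d\gamma)$ with $h\in C_{\rm b}^\infty(\R^n)$ and $\varphi_1,\dots,\varphi_n\in C_0^\infty(\R^d)$. For such a $\Phi$ and $e\in\R^d$, put
\[
\Psi_{e,\Phi}(\gamma):=\Big|e-\sum_{x\in\gamma}\nabla_x\Phi(\gamma)\Big|^2+\sum_{x\in\gamma}|\nabla_x\Phi(\gamma)|^2 .
\]
Let $\nu$ be a stationary point process with intensity $\varrho(\nu)>0$ and reduced Palm measure $\nu^0$. Its self-diffusion matrix $\alpha_\nu$ is defined by the usual variational formula (cf.\ \cite{DFGW,O98a}):
\[
e\cdot\alpha_\nu e:=\inf_\Phi\int\Psi_{e,\Phi}\,d\nu^0 .
\]
We put $\lambda(\nu):=\varrho(\nu)\inf_{|e|=1}e\cdot\alpha_\nu e$, and $\lambda(\nu):=0$ if $\varrho(\nu)=0$.

\begin{thm}\label{selfdiff}
Let $d\ge2$ and $\beta>0$. Let $\nu$ be a stationary Coulomb gas, with ergodic decomposition $\nu=\int\nu'\,\pi(d\nu')$. Then
\[
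\pi(\lambda(\nu')<\epsilon)\le C\epsilon,\qquad\epsilon>0 .
\]
In particular, $\alpha_{\nu'}$ is positive definite for $\pi$-a.e.\ $\nu'$, and $\alpha_\nu\ge c\,{\rm Id}$.
\end{thm}

\Proof By dominated convergence, the infimum in $\lambda(\nu')$ may be taken over one countable family of pairs $(e_m,\Phi_m)$, $|e_m|=1$, for all $\nu'$ with finite local moments. So $\{\lambda<\epsilon\}$ corresponds to a countable union of disjoint invariant events $A_m$ such that
\[
\varrho(\nu')\int\Psi_{e_m,\Phi_m}\,d(\nu')^0<\epsilon\qquad\text{for the components $\nu'$ carried by $A_m$}.
\]
It suffices to bound $\nu(A)$, where $A:=A_1\cup\dots\cup A_n$.

Fix $R\ge R_1$. Let $\theta_1,\dots,\theta_n$ be cylinder functions with values in $[0,1]$ which depend only on the configuration outside $B(2R)$, and evaluate them at $\sum_i\varepsilon_{x_i-a_N}$. Given $a_N$, apply Proposition~\ref{coer} with $\Lambda=B(a_N,R)$, $\xi=\sum_m\theta_me_m$, and
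\[
F=\sum_{m=1}^n\theta_mF^m,\qquad F^m(\x):=e_m\cdot(x_1-a_N)+\Phi_m\Big(\sum_{j\ne1}\varepsilon_{x_j-x_1}\Big).
\]
We have $\sup|\xi|\le n$ and $|F_i-\xi\cdot(x_i-a_N)|\le M:=\sum_m\sup|\Phi_m|$. Since $\nabla^\Lambda\theta_m=0$,
\[
|\nabla^\Lambda F_i|^2\le\Big|\sum_m\theta_m\nabla F_i^m\Big|^2 .
\]
Note that $|\nabla F^m_i|^2$ is $\Psi_{e_m,\Phi_m}$ evaluated at the configuration seen from $x_i$.

Replace $\one_\Lambda(x_i)$ by $\eta(x_i-a_N)$, where $\eta$ is continuous and $\one_{B(R)}\le\eta\le\one_{B(2R)}$. All functions under the expectations are then vaguely continuous, and they grow at most polynomially in a local particle number. By \eqref{num}, we may average over $a_N$ and pass to the limit $\nu$.

Next, let $\theta_m\to\one_{A_m}$ in $\nu$-probability. This is possible because $A_m$ is invariant: a cylinder approximation of $\one_{A_m}$ remains equally good after being translated out of $B(2R)$. By dominated convergence and Campbell's formula, we arrive at
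\[
\nu(A)\le\frac{Cn}R+C\big(\epsilon\,\nu(A)+M^2R^{-2}\big)^{1/2}.
\]
Letting $R\to\infty$ gives $\nu(A)\le C\epsilon$.

Finally, $\lambda(\nu)\ge\int\lambda\,d\pi\ge c$, and $\varrho(\nu)\le C$ by \eqref{num}. Hence $\alpha_\nu\ge c\,{\rm Id}$.\qed

\begin{rem}\label{gin}{\rm
For the Ginibre point process, Theorem~\ref{selfdiff} gives $\alpha_\nu\ge c\,{\rm Id}$. The disagreement with \cite{O21} does not depend on the variational formula. By \cite{KO}, the dynamics \eqref{sde} near the origin converges as $N\to\infty$, up to a choice of units, to the Ginibre interacting Brownian motion. For $a=0$ and fixed $R$ and $t$, the bound \eqref{m2} passes to this limit, by \eqref{num}. Take $R\ge\max(R_0,\sqrt t\,)$ and use translation invariance. It follows that, under the Palm measure, the tagged particle satisfies $|X(t)-X(0)|\ge c\sqrt t$ with probability at least $c$, for every $t>0$. So its diffusive rescaling does not tend to zero.}
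\end{rem}

\subsection{Scaling limit}

The last result is obtained by the martingale method of \cite{KV}. We apply it before the thermodynamic limit, so that no construction of the infinite dynamics is needed.

\begin{thm}\label{ip}
Let $d\ge2$ and $\beta>0$. The laws of $w_N:=X_1(\cdot)-X_1(0)$ are tight in $C([0,\infty),\R^d)$. Let $w$ be a limit point as $N\to\infty$. Then, as $\epsilon\to0$, the process $\epsilon\,w(\epsilon^{-2}\,\cdot)$ converges in law to $\Sigma^{1/2}\omega$. Here $\omega$ is a standard Brownian motion, and $\Sigma$ is an independent random nonnegative definite matrix with ${\bf E}\,\Sigma=\sigma^2{\rm Id}$, $c\le\sigma^2\le2$.
\end{thm}

\Proof By \eqref{lz}, ${\bf E}|w_N(t)-w_N(s)|^4\le C(t-s)^2$. This gives the tightness of $(w_N)$, and also that of the rescalings of $w$.

Let $f(\x):=x_1$, whose components belong to $D(\EE)$. Let $\Pi$ be the spectral resolution of $-\cal L$, and put $\tau_N(d\lambda):=\lambda\,\E|\Pi(d\lambda)f|^2$. This measure has total mass $d$. Along a subsequence, $w_N\to w$ in law and $\tau_N\to\tau$ weakly on $[0,\infty]$. Choose $\lambda_N\to0$ so slowly that $\tau_N([0,\lambda_N])\to\tau(\{0\})$, and put $F:=\Pi([0,\lambda_N])f$. Then $\E|{\cal L}F|^2\le d\lambda_N$, and
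\[
M_N(t):=F({\bf X}(t))-F({\bf X}(0))-\int_0^t{\cal L}F({\bf X}(s))\,ds
\]
is a martingale with stationary increments and ${\bf E}|M_N(1)|^2\le2d$. By the spectral theorem applied to $f-F$,
\[
\limsup_{N\to\infty}{\bf E}|w_N(n)-M_N(n)|^2\le2\int_{(0,\infty]}\frac{1-e^{-n\lambda}}\lambda\,\tau(d\lambda)=o(n)\qquad\text{as }n\to\infty .
\]

Along a further subsequence, $(w_N,(M_N(n))_{n\ge0})$ converges in law to some $(w,M)$. By the uniform $L^2$ bound, $M$ is a martingale with stationary, square integrable increments. By Fatou's lemma, ${\bf E}|w(n)-M(n)|^2=o(n)$.

By the central limit theorem for stationary martingale differences (see \cite{HH}), the finite-dimensional distributions of $\epsilon M(\lfloor\epsilon^{-2}\cdot\rfloor)$ converge to those of $\Sigma^{1/2}\omega$. Here $\Sigma$ is the conditional expectation of $M(1)M(1)^{\top}$ given the invariant $\sigma$-algebra. The same convergence then holds for $w$. Finally,
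\[
{\bf E}\,\Sigma=\lim_{n\to\infty}n^{-1}\,{\bf E}\big[w(n)w(n)^\top\big].
\]
This matrix is scalar, by the rotation invariance of $H$. The bounds on $\sigma^2$ follow from \eqref{msd}, which passes to $w$ by the fourth moment estimate.\qed

\begin{thebibliography}{99}\small

\bibitem{AS} S. Armstrong and S. Serfaty, Local laws and rigidity for Coulomb gases at any temperature, {\it Ann. Probab.} {\bf 49} (2021), 46--121.

\bibitem{AS2} S. Armstrong and S. Serfaty, Thermal approximation of the equilibrium measure and obstacle problem, {\it Ann. Fac. Sci. Toulouse Math.} {\bf 31} (2022).

\bibitem{CH} A. Cohen and F. Hern\'andez, A simple bound on fluctuations in the 3D Coulomb gas, arXiv:2510.27129.

\bibitem{DFGW} A. De Masi, P. A. Ferrari, S. Goldstein, and W. D. Wick, An invariance principle for reversible Markov processes. Applications to random motions in random environments, {\it J. Stat. Phys.} {\bf 55} (1989), 787--855.

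\bibitem{FOT} M. Fukushima, Y. Oshima, and M. Takeda, {\it Dirichlet Forms and Symmetric Markov Processes}, de Gruyter, 1994.

\bibitem{GP} S. Ghosh and Y. Peres, Rigidity and tolerance in point processes: Gaussian zeros and Ginibre eigenvalues, {\it Duke Math. J.} {\bf 166} (2017), 1789--1858.

\bibitem{GuP} M. Z. Guo and G. Papanicolaou, Self-diffusion of interacting Brownian particles, in {\it Probabilistic Methods in Mathematical Physics}, Academic Press, 1987.

\bibitem{HH} P. Hall and C. C. Heyde, {\it Martingale Limit Theory and Its Application}, Academic Press, 1980.

\bibitem{KO} Y. Kawamoto and H. Osada, Finite-particle approximations for interacting Brownian particles with logarithmic potentials, {\it J. Math. Soc. Japan} {\bf 70} (2018), 921--952.

\bibitem{KV} C. Kipnis and S. R. S. Varadhan, Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions, {\it Comm. Math. Phys.} {\bf 104} (1986), 1--19.

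\bibitem{KLR} Yu. Kondratiev, E. Lytvynov, and M. R\"ockner, Infinite interacting diffusion particles I: Equilibrium process and its scaling limit, {\it Forum Math.} {\bf 18} (2006), 9--43.

\bibitem{Le} T. Lebl\'e, The two-dimensional one-component plasma is hyperuniform, arXiv:2104.05109.

\bibitem{LZ} T. J. Lyons and W. Zheng, A crossing estimate for the canonical process on a Dirichlet space and a tightness result, {\it Ast\'erisque} {\bf 157--158} (1988), 249--271.

\bibitem{NZ} X. X. Nguyen and H. Zessin, Integral and differential characterizations of the Gibbs process, {\it Math. Nachr.} {\bf 88} (1979), 105--115.

\bibitem{O98a} H. Osada, An invariance principle for Markov processes and Brownian particles with singular interaction, {\it Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 34} (1998), 217--248.

\bibitem{O98b} H. Osada, Positivity of the self-diffusion matrix of interacting Brownian particles with hard core, {\it Probab. Theory Related Fields} {\bf 112} (1998), 53--90.

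\bibitem{O12} H. Osada, Infinite-dimensional stochastic differential equations related to random matrices, {\it Probab. Theory Related Fields} {\bf 153} (2012), 471--509.

\bibitem{O21} H. Osada, Ginibre interacting Brownian motion in infinite dimensions is sub-diffusive, arXiv:2109.14833.

\bibitem{OO} H. Osada and S. Osada, Infinite-dimensional stochastic differential equations for Coulomb random point fields, preprint, 2025.

\bibitem{Sp} H. Spohn, Tracer diffusion in lattice gases, {\it J. Stat. Phys.} {\bf 59} (1990), 1227--1239.

\bibitem{T1} E. Thoma, Overcrowding and separation estimates for the Coulomb gas, {\it Comm. Pure Appl. Math.} {\bf 77} (2024).

\bibitem{T2} E. Thoma, A maximum principle for the Coulomb gas: microscopic density bounds, confinement estimates, and high temperature limits, arXiv:2501.02733.

\end{thebibliography}

\end{document}
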